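# On Planarity, Stable Marriage and Minimum Bisection

Claude

*Autonomous unpublished manuscript*

## Abstract

Sex-Equal Stable Marriage (SESM) and Balanced Stable Marriage (BSM) ask for a stable matching that treats the two sides evenly. Gupta, Saurabh and Zehavi determined how their complexity depends on treewidth. We study planar instances. There, both problems meet the same obstacle as Minimum Bisection and Densest $k$-Subgraph, whose complexity on planar graphs has been open for decades.

We prove that, unless FPT = W[1], none of these four problems is solvable in polynomial time on planar inputs. Under the Exponential-Time Hypothesis (ETH), none is solvable in time $n^{o(\sqrt{\log n})}$. For the two graph problems, this holds on connected cubic planar graphs. For the two marriage problems, it holds with preference lists of length at most three. We also show that the known $n^{O(\mathrm{tw})}$-time algorithms for SESM and BSM remain optimal on planar instances.

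## 1 Introduction

Every instance of Stable Marriage has a stable matching [11], but the matching found by deferred acceptance is the best one for one side and the worst one for the other. SESM and BSM are two standard ways to ask for a compromise. The stable matchings of an instance correspond to the closed sets of an acyclic digraph, its rotation digraph [16]. Optimizing one linear function over closed sets is a minimum cut problem. SESM and BSM add a single global requirement, which balances the two sides, and this makes them NP-hard [7, 18].

Gupta, Saurabh and Zehavi [14] asked which restrictions on the underlying graph remove this hardness, and answered the question for treewidth. Planarity is the natural next restriction. On planar graphs, however, the complexity of minimum cut with one balance requirement is itself an old open problem. Its best known forms are Minimum Bisection and Densest $k$-Subgraph. For neither problem has a polynomial-time algorithm or a hardness proof been known on planar graphs.

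We show that all four problems are hard on planar inputs. Our starting point is a device from [14], in which exponentially growing weights force one choice from each of several groups. An NP-hardness proof cannot afford such weights. A reduction from a parameterized problem can, and this suffices to rule out polynomial time.

### 1.1 Related Work

**Sex-Equality and Balance.** Kato [18] proved that SESM is NP-hard, and Feder [7] proved the same for BSM. McDermid and Irving [21] showed that SESM stays NP-hard with lists of length three. Gupta, Saurabh and Zehavi [14] solved both problems in time $n^{O(\mathrm{tw})}$, where $\mathrm{tw}$ is the treewidth of the primal graph. They proved a matching lower bound, using non-planar instances. Cheng and Rosenbaum [2] studied restricted preferences through the structure of the rotation poset.

**Minimum Bisection.** This problem is NP-hard [13], even on cubic graphs [1], and it is fixed-parameter tractable in the size of the cut [6]. On planar graphs it can be solved in time $2^{O(\sqrt n)}$ [17], and it has a bicriteria approximation scheme [10]. Papadimitriou and Sideri [22] gave a polynomial-time algorithm for grid graphs without holes, and showed that the case of grid graphs with holes is equivalent to the planar case. The complexity of the planar case is left open in [10, 22]. Feige and Yahalom [8] studied balanced one-way cuts in general digraphs, which are close to our intermediate problem.

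**Densest $k$-Subgraph.** The study of this problem on special graph classes goes back to Corneil and Perl [4]. The planar case has remained open. The variant in which the subgraph must be connected is NP-hard on planar graphs [19].

**Techniques.** We borrow the following ideas.

- Geometric weights, happy pairs and the selector gadget of Section 6.2 come from [14].
- The grid formulation of Clique is Marx's Grid Tiling [20].
- Enforcing agreement by making shared parts cheaper appears in lower bounds for planar Steiner problems [3].
- Realizing a poset by rotations [16, 21] and replacing weighted vertices by large grids [22] are standard.
- Problems with few nondeterministic choices have long been used as evidence against polynomial time [23].

The main new ingredient is the planar digraph of Section 4.

### 1.2 Our Contribution

Our main result concerns the two graph problems.

**Theorem 1.** *Unless FPT = W[1], neither Minimum Bisection nor Densest $k$-Subgraph is solvable in polynomial time on connected cubic planar graphs. Unless ETH fails, neither is solvable on these graphs in time $n^{o(\sqrt{\log n})}$.*

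The same core construction applies to fair stable matchings.

**Theorem 2.** *Unless FPT = W[1], neither SESM nor BSM is solvable in polynomial time on instances with a planar primal graph and lists of length at most three. Unless ETH fails, neither is solvable on these instances in time $n^{o(\sqrt{\log n})}$.*

With long lists, a simpler construction extends the lower bound of [14] to planar instances.

**Theorem 3.** *On instances with a planar primal graph, SESM and BSM are W[1]-hard with respect to the treewidth $\mathrm{tw}$ of that graph. Unless ETH fails, neither is solvable on these instances in time $f(\mathrm{tw})\cdot n^{o(\mathrm{tw})}$ for any computable function $f$.*

Theorems 1 and 2 do not assert NP-hardness, which we leave open. They rule out polynomial time under the standard assumption of parameterized complexity. We know of no earlier superpolynomial lower bound for any of the four problems on planar inputs.

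## 2 Preliminaries

We write $[N]=\{1,\dots,N\}$. For a function $\omega$ on vertices and a vertex set $S$, we write $\omega(S)=\sum_{v\in S}\omega(v)$. For parameterized complexity, treewidth and ETH, see [5].

### 2.1 Stable Marriage

An instance consists of $n$ agents, divided into men and women. Each agent $a$ strictly ranks some agents of the other sex, and $\mathrm{pos}_a(b)$ is the position of $b$ in this list. Acceptability is mutual, and the *primal graph* joins the acceptable pairs.

An acceptable pair *blocks* a matching if each of its two members is unmatched or prefers the other member to their partner. A matching is *stable* if no pair blocks it. For a stable matching $\mu$, let

$$\mathrm{sat}_M(\mu)=\sum_{(m,w)\in\mu}\mathrm{pos}_m(w),\qquad \mathrm{sat}_W(\mu)=\sum_{(m,w)\in\mu}\mathrm{pos}_w(m).$$

SESM minimizes $|\mathrm{sat}_M(\mu)-\mathrm{sat}_W(\mu)|$ over stable matchings. BSM minimizes $\max\{\mathrm{sat}_M(\mu),\mathrm{sat}_W(\mu)\}$.

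**Proposition 1 ([12]).** *All stable matchings of an instance match the same set of agents.*

A *happy pair* consists of two agents who rank each other first. They are matched together in every stable matching. To put a *filler* at some position in the list of an agent $a$, we create a new happy pair. We insert its member of the sex opposite to $a$ at that position, and append $a$ to that member's list. In the primal graph, this attaches a pendant path to $a$.

### 2.2 Cuts and Closed Sets

A *bisection* of a graph is a partition of its vertices into two sides of equal size. Its *width* is the number of edges between the sides. Minimum Bisection asks for a bisection of minimum width. Densest $k$-Subgraph asks for $k$ vertices that span as many edges as possible, where $k$ is part of the input. Outside the name of this problem, $k$ always has the meaning given in Section 2.3.

A vertex set $S$ of a digraph is *closed* if $u\in S$ implies $v\in S$ for every arc $u\to v$. Our intermediate problem is the following.

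> **Balanced Closure.** Given a directed acyclic graph (DAG) $D$ with positive integer vertex weights $\omega$, written in unary, decide whether some closed set has weight exactly $\omega(V(D))/2$.

### 2.3 The Source Problem

In Multicolored Clique we are given a graph $G$ and a partition of $V(G)$ into classes $V^1,\dots,V^k$. The question is whether $G$ has a clique with one vertex in each class.

**Proposition 2 ([5, 9, 15]).** *Multicolored Clique is W[1]-hard with respect to $k$. Unless ETH fails, it cannot be solved in time $f(k)\cdot|V(G)|^{o(k)}$ for any computable $f$, and 3-Coloring on $q$-vertex graphs cannot be solved in time $2^{o(q)}$.*

Call a reduction from Multicolored Clique *admissible* if it runs in time $2^{O(k^2)}|V(G)|^{O(1)}$. An admissible reduction followed by a polynomial-time reduction is admissible.

**Lemma 1.** *Suppose that there is an admissible reduction to a problem $\Pi$. Then $\Pi$ is not solvable in polynomial time unless FPT = W[1], and it is not solvable in time $n^{o(\sqrt{\log n})}$ unless ETH fails.*

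*Proof.* A polynomial-time algorithm for $\Pi$ would solve Multicolored Clique in time $2^{O(k^2)}|V(G)|^{O(1)}$. This proves the first claim.

For the second claim, take an instance of 3-Coloring with $q$ vertices. Split its vertices into $k=\lceil q^{1/3}\rceil$ parts of size at most $\lceil q^{2/3}\rceil$. Let $V^i$ be the set of proper 3-colorings of part $i$. Join two colorings of different parts if their union is proper. The resulting graph $G$ has a multicolored clique if and only if the instance is 3-colorable.

Both $2^{k^2}$ and $|V(G)|$ are $2^{O(q^{2/3})}$. Hence the reduction runs in time $2^{O(q^{2/3})}$ and outputs an instance of size $n\le 2^{O(q^{2/3})}$. On this instance, time $n^{o(\sqrt{\log n})}$ is $2^{o(q)}$. ∎

We use Multicolored Clique in its grid form [20]. A *cell* is a pair $(i,j)\in[k]^2$. If $i\ne j$, its *values* are the pairs $(u,v)\in V^i\times V^j$ with $uv\in E(G)$. If $i=j$, they are the pairs $(u,u)$ with $u\in V^i$.

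A *link* is a pair of neighboring cells. Values of the cells $(i,j)$ and $(i,j+1)$ are *compatible* if their first vertices agree. Values of $(i,j)$ and $(i+1,j)$ are compatible if their second vertices agree. A *tiling* gives each cell a value so that the two values on every link are compatible.

In a tiling, all cells $(i,\cdot)$ have the same first vertex $u_i$, and all cells $(\cdot,j)$ have the same second vertex $v_j$. The diagonal cells give $u_i=v_i$, and the other cells make these vertices pairwise adjacent. Conversely, every multicolored clique defines a tiling. So **a tiling exists if and only if $G$ has a multicolored clique**.

Let $N=|V(G)|^2$. We identify the values of each cell with distinct numbers in $[N]$. We may assume that $k\geq 2$, that $N\ge2$, and that every link has a compatible pair of values.

## 3 Overview

**Choices.** Closed sets are preserved by unions and intersections. Arcs alone therefore cannot require that exactly one of several vertices be chosen. We use the balance requirement for this purpose. With weights that grow geometrically, it forces one choice from each of $g$ groups, at the price of a factor $2^{O(g)}$ in size. We need only $g\le 3k^2$ groups, one for each cell and one for each link.

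**Communication in the plane.** A cell must announce its value to four neighbors. Joining each possible value directly to all four would create a $K_{3,3}$ minor. Instead, the values are placed on the diagonal of a directed grid. A chosen value forces two opposite quadrants into the closed set. These quadrants meet each side of the grid in an initial segment, whose length determines the value.

A second directed grid, placed between two neighboring cells, chooses a compatible pair and produces initial segments of its own. Costs make the two segments at each interface have equal length.

**From closed sets to the four problems.** For Minimum Bisection, each arc becomes a path of three edges whose ends are forced to opposite sides. The path is cut once if the arc is respected, and three times otherwise. For SESM and BSM, each vertex becomes a rotation and each arc becomes a potential blocking pair.

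## 4 Closed Sets in Planar Digraphs

In this section we prove the following statement.

**Lemma 2.** *There is an admissible reduction to Balanced Closure that outputs planar DAGs with at least one arc and even total weight.*

### 4.1 Selection by Weights

Let $D$ be a DAG on $\nu$ vertices, in which every vertex has an integer *cost*. Let $\Sigma_0,\dots,\Sigma_{g-1}$, with $g\ge 1$, be disjoint nonempty sets of sources of $D$. We call these sets *groups* and their members *selectors*. Assume that only selectors can have negative cost.

A closed set is *good* if it contains exactly one selector from each group and has total cost $0$. Put $M=1+\sum_v|\mathrm{cost}(v)|$.

**Lemma 3.** *In time $2^{O(g)}(\nu M)^{O(1)}$, one can construct an instance $(D',\omega)$ of Balanced Closure that is a yes-instance if and only if $D$ has a good closed set. The digraph $D'$ consists of $D$, some isolated vertices and one isolated arc. Its total weight is even.*

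*Proof.* We define the weights in three steps.

*Step 1: an exact target.* Let $\Lambda=(\nu+1)M$. Define

$$\omega_1(v)=\begin{cases}2^i\Lambda+M+\mathrm{cost}(v)&\text{if }v\in\Sigma_i,\\ \mathrm{cost}(v)&\text{if $v$ is not a selector,}\end{cases}\qquad T_1=(2^g-1)\Lambda+gM.$$

These weights are nonnegative. For a set $S$ with $s_i=|S\cap\Sigma_i|$, we have

$$\omega_1(S)-T_1=\Lambda\Big(\sum_i s_i2^i-(2^g-1)\Big)+M\Big(\sum_i s_i-g\Big)+\mathrm{cost}(S).$$

The last term has absolute value less than $M$. The sum of the last two terms has absolute value less than $\Lambda$. Hence $\omega_1(S)=T_1$ if and only if

$$\sum_i s_i2^i=2^g-1,\qquad \sum_i s_i=g,\qquad \mathrm{cost}(S)=0.$$

The first two equations force $s_i=1$ for all $i$. To see this, view the first as a way of writing $2^g-1$ as a sum of powers of two. Repeatedly merge two equal powers into one. Each merge reduces the number of terms, and the process ends with the binary expansion, which has $g$ terms. By the second equation, no merge took place.

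Thus a closed set has $\omega_1$-weight $T_1$ if and only if it is good.

*Step 2: positive weights.* Put $\omega(v)=(2\nu+1)\omega_1(v)+1$ for $v\in V(D)$. Add $\nu$ isolated vertices of weight $1$, and let $T=(2\nu+1)T_1+\nu$.

A set consisting of $S\subseteq V(D)$ and $r$ new vertices has weight $(2\nu+1)\omega_1(S)+|S|+r$, where $0\le |S|+r\le2\nu$. This equals $T$ if and only if $\omega_1(S)=T_1$ and $r=\nu-|S|$. So a closed set of weight $T$ exists if and only if $D$ has a good closed set.

*Step 3: balance.* Let $U$ be the total weight so far. Add two vertices $y,y'$ and the arc $y'\to y$, with $\omega(y)=U+T$ and $\omega(y')=3T$. The total weight becomes $2(U+2T)$.

A closed set containing neither new vertex has weight at most $U$. A closed set containing both has weight at least $U+4T$. So a closed set of weight $U+2T$ consists of $y$ and an old closed set of weight $T$. Conversely, every such set is closed and has weight $U+2T$. ∎

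### 4.2 Reduction

We construct a DAG $D$ with costs and groups from the grid form of Multicolored Clique.

**Cell Gadget.** For each cell, take a copy of the grid graph on $[N]^2$. Direct each edge away from the diagonal $a+b=N+1$, that is, towards the endpoint $(a,b)$ with the larger value of $|a+b-N-1|$.

For each value $x$ of the cell, add a selector with a single arc to $(x,N+1-x)$. These selectors form one group. The grid vertices reachable from the selector of $x$ are

$$\{(a,b):a\le x,\ b\le N+1-x\}\ \cup\ \{(a,b):a\ge x,\ b\ge N+1-x\}.\tag{1}$$

Each of the four sides of the grid contains exactly one of the corners $(1,1)$ and $(N,N)$. Number the vertices of the side from $1$ to $N$, starting at this corner. By (1), the selector of $x$ reaches exactly the first $\pi_s(x)$ vertices of side $s$, where

$$\pi_s(x)=\begin{cases}x&\text{for the sides $b=1$ and $a=N$,}\\ N+1-x&\text{for the sides $a=1$ and $b=N$.}\end{cases}$$

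Each function $\pi_s$ is injective.

**Layout.** Draw the grid of cell $(i,j)$ as a slightly shrunken copy of the unit square $[i-1,i]\times[j-1,j]$. Call a point of $\mathbb Z^2$ *even* if the sum of its coordinates is even. A unit square has two even corners, and they are diagonally opposite. Place the grid corners $(1,1)$ and $(N,N)$ at these two corners.

The common side of two neighboring unit squares has exactly one even endpoint. Therefore, on every link, **the two facing sides are numbered from the same end**.

**Link Gadget.** Consider a link between cells $C$ and $C'$, with facing sides $s$ and $s'$. Take another copy of the grid on $[N]^2$, and direct each edge towards the endpoint with the smaller coordinate sum. Add two *port rows*, $p_1,\dots,p_N$ and $p'_1,\dots,p'_N$. For $t\in[N]$:

- the port $p_t$ receives an arc from the $t$-th vertex of $s$, and an arc from the vertex $(t,1)$ of the link grid;
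- the port $p'_t$ receives an arc from the $t$-th vertex of $s'$, and an arc from the vertex $(1,t)$ of the link grid.

Ports have no outgoing arcs.

For each compatible pair $(x,x')$ of values of $C$ and $C'$, add a selector with a single arc to the vertex $(\pi_s(x),\pi_{s'}(x'))$ of the link grid. These selectors form one group. The selector of $(x,x')$ reaches exactly the first $\pi_s(x)$ ports of the first row and the first $\pi_{s'}(x')$ ports of the second row.

**Costs.** Grid vertices have cost $0$ and ports have cost $2$. The cost of a selector is minus the number of ports reachable from it.

### 4.3 Planarity

**Lemma 4.** *The digraph $D$ is acyclic and planar.*

*Proof.* Selectors are sources, ports are sinks, and each grid is acyclic. No arc joins two different grids. Hence $D$ is acyclic.

The cell grids are already drawn. Each link has a narrow rectangular gap between its facing sides $s$ and $s'$, and different gaps have disjoint interiors. Inside the gap, draw the link grid as a thin rhombus. Put $(1,1)$ at the end from which $s$ and $s'$ are numbered, and $(N,N)$ at the other end. Reflect the rhombus if necessary, so that its side $\{(t,1)\}$ faces $s$ and its side $\{(1,t)\}$ faces $s'$.

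The vertices of $s$ and the vertices $(t,1)$ appear in the same order along the gap. So the $N$ two-edge paths through $p_1,\dots,p_N$ can be drawn without crossings. The same holds on the other side of the rhombus. Finally, every selector has degree one and can be drawn next to its neighbor. ∎

### 4.4 Correctness

**Lemma 5.** *The digraph $D$ has a good closed set if and only if there is a tiling.*

*Proof.* Let $S$ be a closed set with exactly one selector from each group. Consider a port row $P$. Exactly two selectors of $S$ reach $P$: one from the adjacent cell and one from the link that contains $P$. They reach initial segments of $P$, say of lengths $\alpha_P$ and $\beta_P$. Since $S$ is closed, $|S\cap P|\ge\max\{\alpha_P,\beta_P\}$. Distributing the cost of each selector over the rows that it reaches, we obtain

$$\mathrm{cost}(S)=\sum_P\big(2|S\cap P|-\alpha_P-\beta_P\big)\ \ge\ \sum_P|\alpha_P-\beta_P|.\tag{2}$$

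**Forward Direction.** Given a tiling, choose the selector of the assigned value in each cell, and the selector of the assigned pair on each link. Let $S$ be the set of all vertices reachable from the chosen selectors, including the selectors themselves. This set is closed. It contains no further selectors, because selectors are sources. For every row $P$ we have $|S\cap P|=\alpha_P=\beta_P$. Hence $\mathrm{cost}(S)=0$, and $S$ is good.

**Reverse Direction.** Let $S$ be good. By (2), $\alpha_P=\beta_P$ for every row $P$. The functions $\pi_s$ are injective. So on each link, the pair chosen by the link's selector consists of the values chosen in its two cells. Link selectors exist only for compatible pairs. Hence the chosen values form a tiling. ∎

**Summary.** The digraph $D$ has $O(k^2N^2)$ vertices, costs of absolute value at most $4N$, and $g=k^2+2k(k-1)\le3k^2$ groups. Applying Lemma 3 takes time $2^{O(k^2)}N^{O(1)}$ and preserves planarity. With Lemmata 4 and 5, this proves Lemma 2. ∎

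## 5 Minimum Bisection and Densest $k$-Subgraph

In this section we prove Theorem 1. We first obtain a weighted instance of Minimum Bisection, and then remove the weights.

### 5.1 Weighted Bisection

Consider a graph with positive integer vertex weights and edge multiplicities, all written in unary. A *weighted bisection* is a partition of its vertices into two sides of equal weight. Its width is the total multiplicity of the edges between the sides.

**Lemma 6.** *Let $(D,\omega)$ be an instance of Balanced Closure as in Lemma 2. In polynomial time, one can construct a positive integer $B$ and a connected planar graph $H$, with even total weight and even multiplicities, such that $H$ has a weighted bisection of width at most $B$ if and only if $(D,\omega)$ is a yes-instance.*

*Proof.* Let $D$ have $A\ge1$ arcs and total weight $\Omega$. Start with the underlying undirected graph of $D$ and the weights $\omega$. For each arc $e=u\to v$, attach a new leaf $\mathrm{out}_e$ to $u$ and a new leaf $\mathrm{in}_e$ to $v$. Add one isolated vertex $z$. Set

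$$\omega(\mathrm{in}_e)=\Omega,\qquad \omega(\mathrm{out}_e)=(A+1)\Omega,\qquad \omega(z)=A^2\Omega.$$

The resulting graph is planar. Its total weight is $2A^2\Omega+2A\Omega+\Omega$, which is even.

In a weighted bisection, the side containing $z$ has further weight exactly $A\Omega+\Omega/2$. This side cannot contain any $\mathrm{out}_e$, since each of them is too heavy. It must contain every $\mathrm{in}_e$, since otherwise its further weight is at most $A\Omega$. Thus it consists of $z$, all vertices $\mathrm{in}_e$, and a set $S\subseteq V(D)$ of weight $\Omega/2$. Conversely, every such $S$ defines a weighted bisection.

The paths $\mathrm{out}_e,u,v,\mathrm{in}_e$ partition the edges, and the two ends of each path lie on opposite sides. Such a path is cut three times if $u\in S$ and $v\notin S$, and once otherwise. So exactly $A$ edges are cut if $S$ is closed, and at least $A+2$ are cut otherwise.

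Let $Q$ be the number of vertices of the graph, and give each existing edge multiplicity $2Q$. Add fewer than $Q$ edges of multiplicity $2$ to make the graph connected while keeping it planar. Let $B=2Q(A+1)$. A closed set $S$ gives width at most $2QA+2Q=B$. Any other $S$ gives width at least $2Q(A+2)>B$. ∎

### 5.2 Cubic Graphs

**Reduction.** Let $H$ and $B$ be as in Lemma 6, and fix a plane drawing of $H$. Let $L$ be the total multiplicity of its edges, and put $t=4(B+L)$.

Replace each vertex $v$ by a cylindrical *wall* with $h_v=(B+1)\omega(v)$ rows. The vertices of the wall are the pairs $(i,j)\in\mathbb Z_t\times[h_v]$. Each row $\mathbb Z_t\times\{j\}$ is a cycle in the natural order. In addition, $(i,j)$ is adjacent to $(i,j+1)$ whenever $j<h_v$ and $i+j$ is even.

All vertices of the wall have degree three, except for every second vertex of the first row and of the last row. These have degree two, and we call them *stubs*. The stubs of the first row are the vertices $(i,1)$ with $i$ even. For each even $i$, columns $i$ and $i+1$ induce a path that starts at the stub $(i,1)$ and meets every row. We call it a *strand*. The $t/2$ strands of a wall are vertex-disjoint.

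Draw each wall as an annulus in place of its vertex, with the first row on the outside. Replace each edge of $H$ of multiplicity $r$ by $r$ edges drawn side by side. At each wall, attach these *connecting edges* to distinct consecutive stubs of the first row, following their cyclic order in the drawing. There are enough stubs because $t/2\ge L$.

Both $t/2$ and all multiplicities are even. So the unused stubs of the first row are consecutive and even in number, and the same holds for the last row. Join the unused stubs of each of these rows in consecutive pairs. The resulting graph $H^*$ is simple, connected, cubic and planar, and it has polynomial size.

**Lemma 7.** *The graph $H^*$ has a bisection of width at most $B$ if and only if $H$ has a weighted bisection of width at most $B$.*

*Proof.* **Forward Direction.** The wall of $v$ has exactly $t(B+1)\omega(v)$ vertices. Given a weighted bisection of $H$, place each wall entirely on the side of its vertex. This gives a bisection of $H^*$ of the same width.

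**Reverse Direction.** Let $X$ be one side of a bisection of $H^*$ of width at most $B$. Call a row *mixed* if it meets both sides, and *pure* otherwise. A mixed row contains at least two cut edges. So there are at most $B/2$ mixed rows in all of $H^*$, and every wall has a pure row.

All pure rows of one wall lie on the same side. Otherwise, each of its $t/2>B$ strands would contain a cut edge. Let $S$ be the set of vertices of $H$ whose walls have their pure rows in $X$. The set $X$ differs from the union of these walls only inside mixed rows. Hence

$$\big|\,|X|-t(B+1)\omega(S)\,\big|\le tB/2<t(B+1).$$

We have $|X|=t(B+1)\cdot\omega(V(H))/2$, and $\omega(V(H))/2$ is an integer. Therefore $\omega(S)=\omega(V(H))/2$.

Now consider a connecting edge between the wall of a vertex in $S$ and the wall of a vertex outside $S$. Together with the strands starting at its two endpoints, it forms a path that meets both sides of the bisection. This path contains a cut edge. Different connecting edges give vertex-disjoint paths. So there are at most $B$ such connecting edges, and $S$ defines a weighted bisection of width at most $B$. ∎

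**Summary.** Lemmata 2, 6 and 7 give an admissible reduction to Minimum Bisection on connected cubic planar graphs.

In a cubic graph on $n$ vertices, a set $X$ of $n/2$ vertices with $b$ edges leaving it spans exactly $3n/4-b/2$ edges. So a bisection of width at most $B$ exists if and only if some $n/2$ vertices span at least $3n/4-B/2$ edges. Thus we also have an admissible reduction to Densest $k$-Subgraph on the same graphs. Theorem 1 now follows from Lemma 1. ∎

## 6 Sex-Equal and Balanced Stable Marriage

### 6.1 Lists of Length Three

**Reduction.** Let $(D,\omega)$ be a planar instance of Balanced Closure with total weight $\Omega$. Let $d$ be the larger of $2$ and the maximum degree of $D$.

For each vertex $v$, put $r_v=d\,\omega(v)$. The *cycle gadget* of $v$ has men $m_{v,i}$ and women $w_{v,i}$ for $i\in\mathbb Z_{r_v}$. Their lists, from best to worst, are

$$m_{v,i}:\quad w_{v,i},\ \ast,\ w_{v,i+1}\qquad\qquad w_{v,i}:\quad m_{v,i-1},\ \ast,\ m_{v,i}.$$

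The middle positions are filled as follows. For each arc $u\to v$, choose a man of the gadget of $u$ and a woman of the gadget of $v$, and place each in the middle position of the other. We call them an *arc pair*. At each gadget, use distinct indices $i$ for the incident arcs, following their cyclic order in a plane drawing of $D$. This is possible because $r_v\ge d$. Put a filler in every remaining middle position.

The primal graph is planar, all lists have length at most three, and the number $n$ of agents is polynomial in the size of $(D,\omega)$.

For $S\subseteq V(D)$, define a perfect matching $\mu_S$. It matches all happy pairs. It matches $m_{v,i}$ to $w_{v,i+1}$ if $v\in S$, and to $w_{v,i}$ if $v\notin S$.

**Lemma 8.** *The stable matchings are exactly the matchings $\mu_S$ for closed sets $S$. They satisfy*

$$\mathrm{sat}_M(\mu_S)=\frac n2+2d\,\omega(S),\qquad \mathrm{sat}_W(\mu_S)=\frac n2+2d\,\big(\Omega-\omega(S)\big).\tag{3}$$

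*Proof.* In $\mu_\emptyset$, every man has his first choice, so $\mu_\emptyset$ is stable. By Proposition 1, every stable matching $\mu$ is perfect. It also matches all happy pairs.

Each gadget has equally many men and women. So the number of its men matched in arc pairs by $\mu$ equals the number of its women matched in arc pairs. The arcs used by $\mu$ therefore form a circulation in $D$. Since $D$ is acyclic, no arc is used. Hence $\mu$ restricts to one of the two perfect matchings of each cycle, and $\mu=\mu_S$ for some $S$.

Now let $S$ be arbitrary. No happy agent blocks $\mu_S$. No pair inside a cycle gadget blocks it, because all men or all women of that gadget have their first choices. The arc pair of $u\to v$ blocks exactly when both of its members have their last choices, that is, when $u\in S$ and $v\notin S$. So $\mu_S$ is stable if and only if $S$ is closed.

Finally, the men in gadgets of $S$ and the women in the other gadgets have their third choices. Every other agent has their first choice. This gives (3). ∎

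**Summary.** By (3), the following statements are equivalent:

- $(D,\omega)$ is a yes-instance;
- the optimum of SESM is $0$;
- the optimum of BSM is at most $n/2+d\,\Omega$.

Together with Lemmata 1 and 2, this proves Theorem 2. ∎

### 6.2 Planar Instances of Small Treewidth

With long lists, one agent can hold the value of a cell, and the grids of Section 4 are not needed.

**Reduction.** Start from the grid form of Multicolored Clique. For each cell $C$, create a *chain* $c_N\to\dots\to c_1$. The cost of each of its vertices is the number of links that contain $C$.

For each link between cells $C$ and $C'$, create one group. It has a selector for each compatible pair $(x,x')$. This selector has arcs to $c_x$ and $c'_{x'}$, and cost $-x-x'$.

Consider a closed set with one selector from each group. It contains an initial segment $c_1,\dots,c_{\ell_C}$ of each chain. If $(x,x')$ denotes the pair selected on a link, the cost of the set is

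$$\sum_{\text{links }CC'}\big((\ell_C-x)+(\ell_{C'}-x')\big).$$

By closedness, every bracket is nonnegative. So the cost is $0$ exactly when every selected pair equals $(\ell_C,\ell_{C'})$. Hence a good closed set exists if and only if there is a tiling. Apply Lemma 3, and call the resulting instance $(D,\omega)$.

Define $d$ and $\Omega$ as in Section 6.1, and use a cycle gadget for every vertex outside the chains. For a chain, we use the following version of the vertex selector of [14]. It has men $m_0,\dots,m_N$, women $u_1,\dots,u_N$, and one more woman $w$, the *leader*. Their lists are

$$m_t:\ u_t,\ w,\ u_{t+1}\qquad\quad u_t:\ m_{t-1},\ m_t\qquad\quad w:\ m_N,\ m_{N-1},\dots,\ m_0,$$

where the undefined entries $u_0$ and $u_{N+1}$ are omitted.

For an arc from a selector to $c_t$, the arc pair consists of $w$ and a man of the selector's cycle gadget. He places $w$ in his middle position, and she places him between $m_t$ and $m_{t-1}$. Let $e_t\le d$ be the number of men inserted there. For each $t\in[N]$:

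- put $2d\,\omega(c_t)-2$ fillers between $u_t$ and $w$ in the list of $m_t$;
- put $2d\,\omega(c_t)-2-e_t$ fillers between $m_{t-1}$ and $m_t$ in the list of $u_t$.

Both numbers are nonnegative, since $d\ge2$.

**Correctness.** A chain gadget has exactly $N+1$ internal perfect matchings, one for each $\ell\in\{0,\dots,N\}$. In *state* $\ell$, the leader is matched to $m_\ell$. The man $m_t$ is matched to $u_{t+1}$ if $t<\ell$, and to $u_t$ if $t>\ell$. This state represents the set $\{c_1,\dots,c_\ell\}$.

No state has an internal blocking pair. Indeed, the men $m_t$ with $t>\ell$ and the women $u_t$ with $t\le\ell$ have their first choices. Moreover, $w$ prefers $m_\ell$ to every $m_t$ with $t<\ell$, and $u_{t+1}$ is the last choice of $m_t$.

In state $0$, all men of the gadget have their first choices. In state $N$, all its women do. Passing from state $t-1$ to state $t$ increases $\mathrm{sat}_M$ by exactly $2d\,\omega(c_t)$ and decreases $\mathrm{sat}_W$ by the same amount. The arc pair of an arc to $c_t$ blocks exactly when the selector is chosen and $\ell<t$.

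Every gadget has equally many men and women, and the arcs between gadgets form a DAG. So the proof of Lemma 8 applies: the stable matchings correspond to the closed sets of $D$, and (3) holds. The equivalences at the end of Section 6.1 follow as before.

**Planarity and Treewidth.** Place the leaders at the points of a $k\times k$ grid. Each selector's cycle is attached to two neighboring leaders, and the cycles of one link can be drawn side by side between them. The rest of a chain gadget is a path attached only to its leader, so it can be drawn in a face at the leader. Fillers are pendant paths. The components added by Lemma 3 are planar and have treewidth two. Hence the primal graph is planar.

After the leaders are deleted, every component has treewidth at most two. Each component is adjacent to no leader, to one leader, or to two neighboring leaders. So a tree decomposition of the $k\times k$ grid of width $k$ extends to a tree decomposition of the primal graph of width at most $\max\{k,4\}$.

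**Summary.** The reduction runs in time $2^{O(k^2)}|V(G)|^{O(1)}$ and produces a planar instance with $\mathrm{tw}\le\max\{k,4\}$. Theorem 3 follows from Proposition 2. ∎

## 7 Conclusion

Unless FPT = W[1], planarity does not make SESM, BSM, Minimum Bisection or Densest $k$-Subgraph solvable in polynomial time. The common reason is that one balance requirement can force logarithmically many independent choices, and a planar digraph can check their consistency.

Whether these problems are NP-hard on planar inputs remains open, and our way of forcing choices cannot settle this. Suppose that $s=(1,\dots,1)$ is the only solution in $\{0,1,2\}^g$ of $\sum_i s_iw_i=\sum_i w_i$, where the $w_i$ are positive integers. Then the $w_i$ have distinct subset sums, so $\sum_i w_i\ge2^g-1$. It is therefore natural to ask whether all four problems can be solved in quasi-polynomial time on planar inputs.
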